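# Quiver semistability is equivalent to polynomial identity testing

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give randomized polynomial-time algorithms for three problems: semistability of quiver representations with weights in binary, feasibility of Brascamp–Lieb inequalities with exponents in binary, and orbit closure intersection for products of special linear groups acting on arbitrary quivers. All three are equivalent to polynomial identity testing (PIT) for general arithmetic circuits. We also show that every polynomial with a small circuit is, in absolute value and up to a constant, a power of the capacity of a small 3-tensor and of a small Brascamp–Lieb constant. Hence the null cone problem for 3-tensors is PIT-hard, and PIT lies in the class TOCI of Lysikov and Walter. Computing capacities or Brascamp–Lieb constants to polynomially many bits is PosSLP-hard.

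## 1. Introduction

Let a reductive group $G$ act linearly on a Hermitian space. Write $x\approx y$ if the orbit closures of $x$ and $y$ meet. Deciding this is the *orbit closure intersection* (OCI) problem, and the case $y=0$ is the *null cone* problem. The *capacity* of $x$ is $\operatorname{cap}(x)=\inf_g\|gx\|$.

Mulmuley [Mul] conjectured that OCI is in P for explicit actions. The program of noncommutative optimization [BFGOWW] seeks polynomial-time algorithms for null cones and capacities. Lysikov and Walter [LW] defined the class TOCI of problems reducible to OCI for general linear groups acting on tuples of tensors. They proved that it contains graph isomorphism, and asked for the complexity of OCI, in particular whether it lies in NP ∩ coAM.

We study three families. Inputs are rational and written in binary.

**Quivers.** A representation $x$ of a quiver with vertex set $I$ consists of spaces $V_v=\mathbb C^{\alpha_v}$, with $\alpha_v\ge1$, and a linear map for each arrow. Cycles are allowed. The groups $\mathrm{GL}_\alpha=\prod_v\mathrm{GL}(V_v)$ and $\mathrm{SL}_\alpha=\prod_v\mathrm{SL}(V_v)$ act by base change. For $\sigma\in\mathbb R^I$ and a subrepresentation $W$, put $\sigma(W)=\sum_v\sigma_v\dim W_v$. The *King cone* is
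$$\Sigma(x)=\{\sigma:\ \sigma(x)=0,\ \ \sigma(W)\le0\text{ for all subrepresentations }W\}.$$
We call $x$ *$\sigma$-semistable* if $\sigma\in\Sigma(x)$. It is *$\sigma$-stable* if also $\sigma(W)<0$ for every proper nonzero $W$.

**Brascamp–Lieb (BL) data.** A datum consists of surjections $B_j:\mathbb R^n\to\mathbb R^{n_j}$ and exponents $p_j\ge0$. Its *rank* is $\max_j n_j$. The constant $\mathrm{BL}(B,p)\in(0,\infty]$ is the least $C$ such that
$$\int\prod_j f_j(B_jy)^{p_j}\,dy\le C\prod_j\Big(\int f_j\Big)^{p_j}$$
for all integrable $f_j\ge 0$. The datum is *feasible* if this constant is finite. The feasible $p$ form the *BL polytope* of $B$.

**Tensors.** The group $\mathrm{SL}_n^3$ acts on $(\mathbb C^n)^{\otimes3}$.

### 1.1 Previous results

- OCI is in P for simultaneous conjugation [Mul, FS], the left-right action [AGLOW, DM20] and tori [BDMWW].
- Garg, Gurvits, Oliveira and Wigderson [GGOW] decide BL feasibility in time polynomial in the common denominator of the exponents. They ask for polynomial dependence on its logarithm. Rank two is in NP ∩ coNP [FSG], and in fact in P [HIOS]. As of August 2026, it was unknown whether the general problem is NP-hard or solvable in polynomial time [Hor].
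- Semistability for acyclic quivers is decidable in time polynomial in $\max_v|\sigma_v|$, which can be exponential in the input length [IOS].
- The null cone algorithm of [BFGOWW] is polynomial in an inverse gap, which can be exponential for 3-tensors and for $\mathrm{SL}_\alpha$ [FR]. Maar [Maa] obtains polynomial time for quivers of types $A$ and $\hat A$, and for trees with uniform dimension vector.
- The tensor null cone problem lies in the counting hierarchy [APS]. I know of no earlier hardness result for it.

### 1.2 New results

PIT is the set of arithmetic circuits over $\mathbb Z$ that compute the zero polynomial, with no bound on the degree. PosSLP asks whether a circuit without variables computes a positive integer.

**Theorem 1.** Failure of $\sigma$-semistability, and BL infeasibility, are each equivalent to PIT under polynomial-time many-one reductions. In particular, semistability and BL feasibility are in RP. Hardness holds already for BL data of rank at most three. Linear optimization over BL polytopes can be done in polynomial time with a PIT oracle.

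**Theorem 2.** OCI and the null cone problem for $\mathrm{SL}_\alpha$, with the quiver part of the input, are in $\mathrm P^{\mathrm{PIT}}\subseteq\mathrm{BPP}$. Both are PIT-hard, already for star quivers.

The hardness statements come from an analogue of Valiant's universality of the determinant [Val].

**Theorem 3.** From a circuit of size $s$ computing $f(z)$ one can construct in polynomial time:

- **(a)** a BL datum of rank at most three with $\mathrm{BL}(B(z),p)=c\,|f(z)|^{-\varepsilon}$ for all real $z$;
- **(b)** a 3-tensor with $\operatorname{cap}T(z)=c'\,|f(z)|^{\theta}$ for all complex $z$;
- **(c)** a point of $V^{\otimes3}\oplus(V^*)^{\otimes3}$ that lies in the null cone of $\mathrm{GL}(V)$ exactly when $f(z)=0$.

All underlying spaces have dimension $O(s)$, and all entries are $0$, $\pm1$ or $\pm z_i$. The constants $c,c'\in(0,\infty)$ do not depend on $z$. The exponents $\varepsilon,\theta\ge2^{-O(s)}$ are explicit rationals.

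**Corollary 4.**

- **(a)** The null cone problem for 3-tensors is PIT-hard, and $\mathrm{PIT}\in\mathrm{TOCI}$. If that null cone problem is in NP, or if $\mathrm{TOCI}\subseteq\mathrm{NP}$, then $\mathrm{NEXP}\not\subseteq\mathrm{P/poly}$ or the permanent has no polynomial-size arithmetic circuits.
- **(b)** Approximating $\log\operatorname{cap}T$ or $\log\mathrm{BL}(B,p)$ within $2^{-t}$, with $t$ in unary and the value promised finite, is PosSLP-hard under Turing reductions.
- **(c)** Some infeasible BL data of dimension $O(r)$ and bit size $\mathrm{poly}(r)$ have a unique violating subspace, every rational basis of which needs $2^{\Omega(r)}$ bits.

PosSLP is not known to be in the polynomial hierarchy. Under a conjecture of Bürgisser and Jindal [BJ], $\mathrm{PosSLP}\in\mathrm{BPP}$ implies $\mathrm{NP}\subseteq\mathrm{BPP}$. So (b) is evidence that noncommutative optimization has no general algorithm with the guarantees of the ellipsoid method. Part (c) settles, for general BL data, a question on short witnesses raised in [FSG].

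I do not obtain an algorithm for general tensors. Whether TOCI lies in coAM, and how it relates to tensor isomorphism, remain open.

### 1.3 Method

The algorithm is bit scaling for maximum flow [Gab]. It runs on linear networks, similar to those of [ADT], whose cuts are indexed by subspaces. The main new step is to compress the residual network after each bit while preserving all small cuts. The augmenting lemma is in the spirit of the Wong sequences used in [IQS]. The tensor construction uses free supports and exponentially decaying weights, as do the gap bounds of [FR].

## 2. Results used

**(F1)** [MFK, KN] We have $x\approx y$ exactly when all invariant polynomials agree on $x$ and $y$. Each orbit closure contains a unique closed orbit, on which the capacity is attained. So $x\approx y$ implies $\operatorname{cap}x=\operatorname{cap}y$. If $\langle x,Ex\rangle=0$ for all $E\in\operatorname{Lie}G$, then $\operatorname{cap}x=\|x\|$. We use the standard norms.

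**(F2)** [King] A *semi-invariant of weight* $\tau$ is a polynomial satisfying $F(gx)=\prod_v\det(g_v)^{-\tau_v}F(x)$. Semi-invariants span the $\mathrm{SL}_\alpha$-invariants. An integer vector $\sigma$ lies in $\Sigma(x)$ exactly when some semi-invariant whose weight is a positive multiple of $\sigma$ is nonzero at $x$. The $\mathrm{GL}_\alpha$-orbit of a direct sum of $\sigma$-stable representations is closed in the $\sigma$-semistable locus.

**(F3)** [BCCT] Put $\Delta(U)=\sum_jp_j\dim B_jU-\dim U$, and call $U$ *violating* if $\Delta(U)<0$. A datum is feasible exactly when $\Delta(\mathbb R^n)=0$ and no subspace is violating. If $\Delta(U)=0$, then $\mathrm{BL}(B,p)$ is the product of the constants of the induced data $U\to B_jU$ and $\mathbb R^n/U\to\mathbb R^{n_j}/B_jU$.

**(F4)** [DM17, IQS] Let $\mathcal L$ be a linear space of complex $N\times N$ matrices such that $\dim Y-\dim\mathcal LY\le a$ for all subspaces $Y$. Then $\mathbb C^{N\times N}\otimes\mathcal L$ contains a matrix of rank at least $N(N-a)$.

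**(F5)** [GLS, §§6.4–6.5] Suppose a polytope is defined by inequalities of polynomial bit size and has a separation oracle. In oracle-polynomial time one can optimize over it, find its affine hull, and find a relative interior point.

**(F6)** PIT is in coRP [IM]. It many-one reduces to its case without variables [ABKM]. If PIT is in NP, then $\mathrm{NEXP}\not\subseteq\mathrm{P/poly}$ or the permanent has no polynomial-size arithmetic circuits [KI].

## 3. Minimum cuts with binary weights

Fix $V=\mathbb C^n$. A *network of width $d$* is a linear map
$$Z=\begin{pmatrix}A&B\\C&D\end{pmatrix}:\ V^d\oplus\mathbb C^d\longrightarrow V^d\oplus\mathbb C^d .$$
We call the scalar inputs *sources* and the scalar outputs *sinks*. We also view $Z$ as a $d\times d$ array of endomorphisms of $V\oplus\mathbb C$. A scalar matrix $X$ acts on $V^d=\mathbb C^d\otimes V$ as $X\otimes I$, and likewise on $(V\oplus\mathbb C)^d$.

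For a subspace $U\subseteq V$, let $\operatorname{cut}_Z(U)$ be the rank of the induced map
$$Z_U:\ U^d\oplus\mathbb C^d\longrightarrow (V/U)^d\oplus\mathbb C^d .$$
Cuts add under direct sums of networks. They are unchanged when $Z$ is multiplied by a nonzero scalar.

**Theorem 5.** Given $n$ and widths $d_1,\dots,d_m$ in unary, and integers $w_1,\dots,w_m,b\ge0$ in binary, one can construct in polynomial time a circuit $\Phi(Z_1,\dots,Z_m;\xi)$ with the following property. For any complex networks $Z_j$ of these widths, put
$$h(U)=\sum_jw_j\operatorname{cut}_{Z_j}(U).$$
Then $\min_Uh(U)\ge b$ if and only if $\Phi(Z_1,\dots,Z_m;\xi)$ is a nonzero polynomial in $\xi$.

Below, a *generic* choice is a list of complex numbers that is algebraically independent over the field generated by the input and all earlier choices. These choices make up $\xi$.

### 3.1 Compression

**Lemma 6.** Let $Z$ have width $d$, let $\kappa\ge1$, and put $e=\kappa n^2$. For generic $P\in\mathbb C^{e\times d}$ and $Q\in\mathbb C^{d\times e}$, the network $PZQ$ of width $e$ satisfies
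$$\min(\operatorname{cut}_Z(U),\kappa)\le\operatorname{cut}_{PZQ}(U)\le\operatorname{cut}_Z(U)\qquad\text{for all }U .$$

*Proof.* We have $(PZQ)_U=PZ_UQ$, which gives the upper bound.

Let $\mathbb F$ be the field generated by the entries of $Z$. Fix $U$, and obtain $\mathbb F_U$ by adjoining the entries of the reduced echelon basis of $U$. Its transcendence degree over $\mathbb F$ is less than $n^2$.

Split $P$ into $n^2$ blocks $P_i$ of $\kappa$ rows, and $Q$ into $n^2$ blocks $Q_i$ of $\kappa$ columns. For some $i$, the entries of $(P_i,Q_i)$ are algebraically independent over $\mathbb F_U$. Otherwise $\mathbb F_U(P,Q)$ would have transcendence degree less than $n^2+(2ed-n^2)=2ed$ over $\mathbb F$, contrary to genericity.

For this $i$, the rank of $P_iZ_UQ_i$ is the maximum over all matrices of these sizes. The matrix $Z_U$ has a nonzero minor of order $\min(\operatorname{cut}_Z(U),\kappa)$. This minor meets at most $\kappa$ block rows and $\kappa$ block columns, so suitable 0/1 matrices select it. Finally, $P_iZ_UQ_i$ is a submatrix of $PZ_UQ$. ∎

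### 3.2 Pushing flow

To *push $\mu\le d$ units* through $Z$, choose generic $X,G,H\in\mathbb C^{d\times d}$ and form
$$\widetilde Z=\begin{pmatrix}A-X&BG\\HC&HDG\end{pmatrix}.$$
This has the same cuts as $Z$, since $X$ preserves every $U^d$ and $G,H$ are invertible. The push *succeeds* if the leading principal submatrix $M$ of order $nd+\mu$ is invertible. Equivalently, the Schur complement
$$S(X)=D+C(X-A)^{-1}B$$
has rank at least $\mu$.

Suppose the push succeeds. Write the points of the graph of $\widetilde Z$ as
$$\widetilde Z(v,s,s')=(v',t,t'),\qquad v,v'\in V^d,\quad s,t\in\mathbb C^\mu .$$
Since $M$ is invertible, each pair $(v',s')$ determines a unique such point with $t=0$. Define the *residual network* by $Z^\sharp(v',s')=(v,t')$. Pad it with $\mu$ zero sources and sinks, so that it has width $d$.

**Lemma 7.** After a successful push, $\operatorname{cut}_{Z^\sharp}(U)=\operatorname{cut}_Z(U)-\mu$ for all $U$.

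*Proof.* Ignore the padding. The kernels of $\widetilde Z_U$ and $Z^\sharp_U$ are both isomorphic to the space of points of the graph with $v,v'\in U^d$, $t=0$ and $t'=0$. The dimension of the domain of $Z^\sharp_U$ is smaller by $\mu$. ∎

The threshold in the next lemma does not depend on the width. This is essential.

**Lemma 8.** Put $K=3n^4$. If $\operatorname{cut}_Z(U)>K$ for all $U$, then a push of one unit succeeds.

*Proof.* Suppose it fails, so that $S(X)$ vanishes identically. We find a cut of value at most $K$. Substituting $X=(tY)^{-1}$ and expanding in $t$ gives
$$D=0,\qquad CY(AY)^jB=0\quad\text{for all }j\ge0\text{ and }Y\in\mathbb C^{d\times d}. \tag{1}$$

A *trajectory* is a sequence $y_j=(AY)^jBs\in V^d$, for some $Y$ and some $s\in\mathbb C^d$. For a row vector $p\in\mathbb C^{1\times d}$ we have $py_j\in V$. Call $v\in V$ *fresh of level $j$* if, for some trajectory and some $p$,
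$$v=py_j,\qquad py_0=\dots=py_{j-1}=0 .$$

Fix such data and a column $q\in\mathbb C^d$, and put $Y'=Y+qp$. Then $Y'y_i=Yy_i$ for $i<j$, and $Y'y_j=Yy_j+q\otimes v$. So the trajectory of $(Y',s)$ begins
$$y_0,\ \dots,\ y_j,\ \ y_{j+1}+A(q\otimes v).$$
This has two consequences.

1. Applying (1) to $Y'$ and to $Y$ and subtracting gives $C(q\otimes v)=0$.
2. If a row vector $p'$ annihilates $y_0,\dots,y_{j+1}$, then $p'A(q\otimes v)$ is fresh of level $j+1$.

Let $U_j$ be the span of the fresh vectors of level at most $j$. There is $j\le n$ with $U_j=U_{j+1}$. Call this space $U$. Choose a basis of $U$ consisting of fresh vectors of level at most $j$, with a trajectory for each.

Let $\mathcal P$ be the space of row vectors that annihilate the first $n+2$ terms of each chosen trajectory. Each term imposes $n$ linear conditions, so $\operatorname{codim}\mathcal P\le n^2(n+2)$.

Every vector $pBs$ is fresh of level zero, so $B$ maps into $U^d$. By (1) and the first consequence, $D=0$ and $C(U^d)=0$. By the second, $p'A(U^d)\subseteq U$ for all $p'\in\mathcal P$. Hence the image of $Z_U$ lies in $\mathcal P^\perp\otimes(V/U)$, which has dimension at most $n^3(n+2)\le K$. ∎

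### 3.3 Proof of Theorem 5

Put
$$\gamma=(n+1)\sum_jd_j,\qquad\Gamma=K+\gamma,\qquad\kappa=\Gamma+1 .$$
Then $\sum_j\operatorname{cut}_{Z_j}\le\gamma$. Let $L$ be least such that $b$ and all $w_j$ are below $2^L$. Put $\rho_i=2^{i-L}$, and let $\ell$ be the first index with $\rho_\ell>\Gamma$. Define
$$g_i(U)=\sum_j\lfloor\rho_iw_j\rfloor\operatorname{cut}_{Z_j}(U)-\lfloor\rho_ib\rfloor+\Gamma .$$
These functions satisfy
$$g_0=\Gamma,\qquad g_i\ge\rho_i(h-b)+K,\qquad g_\ell=\rho_\ell(h-b)+\Gamma . \tag{2}$$
The binary digits of the $w_j$ and of $b$ determine sets $J_i$ and bits $\beta_i\in\{0,1\}$ with
$$g_{i+1}=2g_i+\sum_{j\in J_i}\operatorname{cut}_{Z_j}-(\Gamma+\beta_i).$$

We maintain networks $N_i$ such that
$$\min(g_i,\kappa)\le\operatorname{cut}_{N_i}\le g_i . \tag{3}$$
For $N_0$ take width $\Gamma$, with $D=I$ and $A,B,C$ zero. For $i=0,\dots,\ell-1$:

1. Form $N'=N_i\oplus N_i\oplus\bigoplus_{j\in J_i}Z_j$.
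2. Push one unit and pass to the residual network, $\Gamma+\beta_i$ times.
3. Compress by Lemma 6 with threshold $\kappa$, and call the result $N_{i+1}$.

Assume (3) holds for $i$. Since $2\kappa-\Gamma-1=\kappa$, we get
$$\min(g_{i+1},\kappa)\le\operatorname{cut}_{N'}-(\Gamma+\beta_i)\le g_{i+1}. \tag{4}$$
If the pushes succeed, Lemmas 7 and 6 give (3) for $i+1$.

Suppose $h\ge b$ everywhere. By (2), the left side of (4) is at least $K$. So before each push all cuts exceed $K$, and by Lemma 8 every push succeeds.

Conversely, suppose every push succeeds. Then $g_\ell\ge\operatorname{cut}_{N_\ell}\ge0$, so (2) gives $h-b\ge-\Gamma/\rho_\ell>-1$. Since $h$ takes integer values, $h\ge b$.

The sequence of operations does not depend on the entries of the $Z_j$. There are at most $\ell(\Gamma+1)$ pushes, and all widths are at most $2\kappa n^2+\sum_jd_j$. Multiply each residual network by $\det M$. This preserves its cuts and replaces $M^{-1}$ by the adjugate, which has polynomial-size division-free circuits [Ber].

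The whole computation is now a polynomial-size circuit in the entries and in $\xi$. Let $\Phi$ be the product of all the determinants $\det M$. It is nonzero at a generic $\xi$ exactly when every push succeeds. ∎

## 4. Algorithms for quivers

### 4.1 The upper bounds in Theorem 1

Let $V=\bigoplus_vV_v=\mathbb C^n$, with projections $e_v$. For an endomorphism $E$ of $V$, each of
$$\dim\frac{EU+U}{U},\qquad\dim\frac{EV+U}{U},\qquad\dim EU$$
is the cut function of a network of width $n$. To see this, use only the first copy of $V$, and put $E$ in the block $A$, $B$ or $C$ respectively.

Let $\sigma$ be integral and put $b=\sum_{\sigma_v>0}\sigma_v\alpha_v$. With $E$ ranging over the arrows and the projections, define
$$h(U)=(b+1)\sum_E\dim\frac{EU+U}{U}+\sum_{\sigma_v>0}\sigma_v\dim\frac{V_v+U}{U}+\sum_{\sigma_v<0}|\sigma_v|\dim e_vU . \tag{5}$$
If $U$ is a subrepresentation, then $h(U)=b-\sigma(U)$. Otherwise $h(U)>b=h(0)$. Thus $x$ is $\sigma$-semistable exactly when $\sigma(x)=0$ and $\min h\ge b$. After clearing denominators in each network, Theorem 5 gives the many-one reduction to PIT.

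A BL datum is a representation of a star quiver. By (F3), feasibility is semistability for the weight that is $1$ at the centre and $-p_j$ at the leaves. Passing to complex subspaces changes nothing, because
$$\Delta(U\cap\bar U)+\Delta(U+\bar U)\le2\Delta(U).$$

With a PIT oracle, binary search on the threshold in Theorem 5 computes $\max_W\sigma(W)$. To find the dimension vector of a maximizer, number the vertices $0,\dots,|I|-1$ and replace $\sigma_v$ by $(n+1)^{|I|}\sigma_v+(n+1)^v$. The last $|I|$ digits of the new optimum in base $n+1$ are such a dimension vector. This is a separation oracle for $\Sigma(x)$, and so for BL polytopes. Now apply (F5). ∎

### 4.2 The upper bound in Theorem 2

We use polynomially many field operations, zero tests and generic choices. Each number is stored as a quotient of two gates of one growing circuit, with the generic choices as variables. A zero test is then one PIT query.

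For $\sigma\in\Sigma(x)$, call a subrepresentation $W$ *critical* if $\sigma(W)=0$.

**Lemma 9.** Given an integral $\sigma\in\Sigma(x)$, one can compute a basis of a unital algebra $\mathcal A\subseteq\operatorname{End}V$ whose invariant subspaces are exactly the critical subrepresentations.

*Proof.* Run §3.3 on (5). Let $Z=N_\ell$, of width $d$. By (2) and (3), $\operatorname{cut}_Z\ge\Gamma$, with equality exactly at the critical subrepresentations.

Let $\mathcal L$ be spanned by $Z$ and the maps $X\oplus0$ for $X\in\mathbb C^{d\times d}$. These are matrices of order $N=(n+1)d$. Given a subspace $Y$, let $U$ be smallest with $Y\subseteq U^d\oplus\mathbb C^d$. Then $\mathcal LY=U^d+ZY$, so
$$\dim Y-\dim\mathcal LY\le\dim\ker Z_U-d\dim U=d-\operatorname{cut}_Z(U)\le d-\Gamma .$$

By (F4), some element of $\mathbb C^{N\times N}\otimes\mathcal L$ has rank at least $N(nd+\Gamma)$. After a perturbation, its coefficient of $Z$ is invertible. After multiplying by the inverse, that coefficient is the identity. Hence a push of $N\Gamma$ units through $Z^{\oplus N}$ succeeds.

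By Lemma 7, the residual network has cut zero exactly at the critical subrepresentations. Both $0$ and $V$ are critical, so its blocks $B,C,D$ vanish. Its cut at $U$ is therefore zero exactly when all $n\times n$ blocks of $A$ preserve $U$. Let $\mathcal A$ be the unital algebra they generate. ∎

**Finding the closed orbit.** Apply (F5) to $\Sigma(x)\cap[-1,1]^I$. This gives the linear span of $\Sigma(x)$ and, after scaling, an integral $\sigma$ in its relative interior. An inequality that is tight at a relative interior point is tight everywhere, so
$$\operatorname{span}\Sigma(x)=\{\tau:\ \tau(W)=0\text{ for all critical }W\}. \tag{6}$$

Compute $\mathcal A$ and its radical $J=\{a\in\mathcal A:\operatorname{tr}(a\mathcal A)=0\}$. The filtration $V\supseteq JV\supseteq J^2V\supseteq\cdots$ consists of critical subrepresentations. Its layers are semisimple $\mathcal A$-modules, hence direct sums of $\sigma$-stable representations.

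At each vertex choose a basis of determinant one adapted to this filtration. Write $x$ in these bases, and delete the off-diagonal blocks to get $x_0$. Then $x_0=\lim_{t\to0}\lambda(t)x$, where $\lambda(t)$ acts by $t^i$ on layer $i$.

We claim that $x\approx x_0$. Let $F$ be a semi-invariant of weight $\tau$. Then
$$F(\lambda(t)x)=t^{-\sum_{i\ge1}\tau(J^iV)}F(x).$$
If $F(x)=0$, this gives $F(x_0)=0$. Otherwise $\tau\in\Sigma(x)$ by (F2), and the exponent is zero by (6). So $F(x_0)=F(x)$ in both cases, and the claim follows from (F1).

The $\mathrm{SL}_\alpha$-orbit of $x_0$ is closed. Indeed, semi-invariants are constant on its closure, so this closure lies in the semistable locus. By (F2) it lies in $\mathrm{GL}_\alpha x_0$. All $\mathrm{SL}_\alpha$-orbits there have the same dimension, since $\mathrm{SL}_\alpha$ is normal. Thus the orbit has empty boundary.

**Comparing closed orbits.** Construct $y_0$ from $y$ in the same way. Then $x\approx y$ exactly when $y_0\in\mathrm{SL}_\alpha x_0$.

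Solve the linear equations for $\operatorname{Hom}(x_0,y_0)$ and take a generic solution $g$. Reject if it is singular. Otherwise we must decide whether $(\det g_v)_v$ lies in the image of $\operatorname{Aut}x_0$ in $(\mathbb C^\times)^I$.

By Schur's lemma, $\operatorname{Aut}x_0$ is a product of general linear groups, one for each isomorphism type of stable summand. Its image is the subtorus generated by the dimension vectors of these summands, viewed as cocharacters. These vectors have the same span as the dimension vectors of the critical subrepresentations of $x$. By (6), the characters trivial on the subtorus form the lattice $\mathbb Z^I\cap\operatorname{span}\Sigma(x)$.

Compute a basis of this lattice by Hermite normal form. Accept exactly when $\prod_v\det(g_v)^{\tau_v}=1$ for every basis vector $\tau$, computing the powers by repeated squaring. ∎

## 5. Circuits as Brascamp–Lieb data

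We normalize circuits, at linear cost, as follows. The gates are $1,\dots,s$. Each is an input labelled by a variable or $\pm1$, or is the sum or product of two distinct earlier gates. Gate $s$ is the output and is not an input. Every other gate is used.

Write $k\to l$ if $k$ is an operand of $l$. Let $u_k$ be the value of gate $k$ at $z$, so $u_s=f(z)$. Let $\nu_k$ count the paths from $k$ to $s$, and let $\nu_0$ be the sum of $\nu_k$ over the input gates. Then
$$\nu_s=1,\qquad\nu_k=\sum_{k\to l}\nu_l\quad(1\le k<s),\qquad\nu_k\le2^{s-k}.$$
Also $\nu_k<\nu_0$ for $k\ge1$, because there are at least two inputs and every other gate is reached by at least two paths from inputs.

### 5.1 Proof of Theorem 3(a)

Fix a rational $0<\varepsilon\le1/\nu_0$, and put $m_k=\varepsilon\nu_k\in(0,1)$. Each gate $k$ has a space $H_k$ and a map $o_k:H_k\to\mathbb R^2$. A gate $k$ with operands $i,j$ also has maps $\iota_{ik},\iota_{jk}:H_k\to\mathbb R^2$.

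| gate | $H_k$ | $\iota_{ik}$ | $\iota_{jk}$ | $o_k$ |
|---|---|---|---|---|
| input $a$ | $\mathbb R\ni t$ | | | $(t,at)$ |
| sum | $\mathbb R^3\ni(t,y,w)$ | $(t,y)$ | $(t,w)$ | $(t,y+w)$ |
| product | $\mathbb R^3\ni(t,y,w)$ | $(t,y)$ | $(y,w)$ | $(t,w)$ |

The datum on $H=\bigoplus_kH_k$ consists of these surjections:

- the projection $\pi_k:H\to H_k$, with exponent $1-m_k$, for each $k$;
- the map $B_k=o_k\pi_k+\sum_{k\to l}\iota_{kl}\pi_l$, with exponent $m_k$, for each $k<s$;
- the second coordinate $B_s$ of $o_s\pi_s$, with exponent $m_s=\varepsilon$.

We change coordinates by unitriangular maps, which preserves the BL constant. On the target of $B_k$, for $k<s$, replace $(a,a')$ by $(a,a'-u_ka)$. Let $\delta_{kl}$ be the new second coordinate of $\iota_{kl}$. On $H_l$, for a gate $l$ with operands $i,j$, use the coordinates $(t_l,\delta_{il},\delta_{jl})$.

The new second coordinate of $o_k$ is a linear form $L_k$. It equals $0$ for an input, $\delta_{ik}+\delta_{jk}$ for a sum, and $u_j\delta_{ik}+\delta_{jk}$ for a product. Thus
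$$B_k=\Big(t_k+(\text{a form on }\textstyle\bigoplus_{l>k}H_l),\ \ L_k+\sum_{k\to l}\delta_{kl}\Big),\qquad B_s=u_st_s+L_s .$$

Let $W$ be the subspace where all the $\delta$'s vanish. If $u_s=0$, then $\Delta(W)=-\varepsilon$, and the constant is infinite. If $u_s\ne0$, then $\Delta(W)=0$, and we factor the constant by (F3).

*The datum on $W$.* Split off the axes $t_1,\dots,t_s$ in this order. At step $k$ only $\pi_k$ and $B_k$ are nonzero on the axis, and their exponents sum to one, so (F3) applies. By Hölder's inequality the factor is $1$ for $k<s$ and $|u_s|^{-\varepsilon}$ for $k=s$.

*The datum on $H/W$.* For $k=s-1,\dots,1$, split off the span of the axes $\delta_{kl}$ with $k\to l$. The maps that are nonzero on it are its coordinates, with exponents $1-m_l$, and their sum, with exponent $m_k=\sum_{k\to l}m_l$. The exponents add up to the dimension, so (F3) applies. This factor is the constant of Young's convolution inequality. It is finite and independent of $z$.

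The product of all the factors is $c\,|f(z)|^{-\varepsilon}$. ∎

With (F6), this proves the hardness part of Theorem 1.

### 5.2 The hardness part of Theorem 2

Take a circuit without variables and $\varepsilon=1/\nu_0$. View the datum as a representation $x$ of a star quiver, and put $\sigma=(1;-p)$. Let $x'$ be the direct sum of the following $\sigma$-semistable representations:

1. for each $k$, a line at the centre mapped identically to the leaves $\pi_k$ and $B_k$;
2. for each $k<s$, the Young datum above;
3. a line at the centre mapped identically to the leaves $B_k$ of all input gates.

Let $\tau\in\Sigma(x')$ have entries $\tau_0$ at the centre, $-a_k$ at $\pi_k$, and $-b_k$ at $B_k$. It vanishes on every summand. The three types of summand give, in turn,
$$a_k=\tau_0-b_k,\qquad b_k=\nu_kb_s,\qquad\tau_0=\nu_0b_s .$$
So $\tau=\tau_0\sigma$. Also $\tau_0\ge0$, because the space at a leaf is a subrepresentation.

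Therefore $\Sigma(x\oplus x')=\Sigma(x)\cap\Sigma(x')$ is the ray through $\sigma$ if $f\ne0$, and is $\{0\}$ if $f=0$. Semi-invariants of weight zero on a star quiver are constant. By (F2), $x\oplus x'$ is in the null cone exactly when $f=0$. ∎

### 5.3 Proof of Corollary 4(c)

Take a circuit of size $O(r)$ that computes $2^{2^r}+(-1)\cdot2^{2^r}$ by repeated squaring. Then $u_s=0$, and $u_k\ne0$ for $k<s$. Take $\varepsilon=2^{-s-2}$, so that $\sum_km_k\le1/4$. We show that every violating subspace $U$ equals $W$.

Put $U_k=\pi_kU$. If $\sum_k\dim U_k>\dim U$, then $\Delta(U)\ge1-3\sum_km_k>0$. Hence $U=\bigoplus_kU_k$.

Write $\dim U_k=d_k'+d_k''$. Here $d'_k$ is the dimension of the intersection with the $t_k$-axis, and $d''_k$ is the dimension of the projection $\bar U_k$ to the $\delta$-coordinates. For $k<s$, split $\dim B_kU=r'_k+r''_k$ in the same way, using the first axis. With $i,j$ denoting the operands of $l$, we have
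$$\Delta(U)=\sum_{k<s}m_k(r'_k-d'_k)+\sum_{l\text{ not an input}}m_l(r''_i+r''_j-d''_l)+\varepsilon(\dim B_sU-d'_s).$$

The brackets in the first sum are nonnegative, because $o_k$ maps the $t_k$-axis onto the first axis. Those in the second are nonnegative, because $r''_i=0$ forces $\delta_{il}$ to vanish on $U_l$. Equality there makes $\bar U_l$ a coordinate subspace.

All $m_k$ are at least $\varepsilon$. So $\Delta(U)<0$ forces both sums to vanish termwise, together with $B_sU=0$ and $d'_s=1$.

For a gate $l$ that is not an input, both coefficients of $L_l$ are nonzero. Thus $L_l$ vanishes on $\bar U_l$ only if $\bar U_l=0$. In particular, $U_s$ is the $t_s$-axis.

Now suppose $U_l$ is the $t_l$-axis and $k\to l$. Then $r''_k=0$, so $\bar U_k=0$. The map $\iota_{kl}$ sends the $t_l$-axis onto the first axis, so $d'_k=r'_k=1$. Hence $U_k$ is the $t_k$-axis, and $U=W$ by downward induction.

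Every basis of $W$ contains a vector with two coordinates in ratio $2^{2^r}$. ∎

## 6. Circuits as tensors

Insert a copy gate on every wire, and renumber the gates $1,\dots,s$ in topological order. Add a root $0$, and regard it as the only operand of each input gate. Input and copy gates are called *unary*. No two binary gates now share an operand. Put $m_k=\nu_k/\nu_0$. Then
$$m_0=1,\qquad 0<m_k<1\ \ (k\ge1),\qquad m_k=\sum_{k\to l}m_l\ \ (0\le k<s).$$

### 6.1 A hypergraph

Take vertices $Y_0,O,O'$, vertices $X_k,Y_k,S_k$ for each gate, and a vertex $O_k$ for each unary gate. Take the following edges, with masses $\mu_e$.

| edge | vertices | mass |
|---|---|---|
| frame of $k$ | $X_k,Y_k,S_k$ | $1-m_k$ |
| binary gate $k$ with operands $i,j$ | $X_k,Y_i,Y_j$ | $m_k$ |
| unary gate $k$ with operand $i$ | $X_k,Y_i,O_k$ | $m_k$ |
| output | $Y_s,O,O'$ | $m_s$ |

Make three disjoint copies. Join the three copies of each of $S_k$, $O_k$, $O$ and $O'$ by a *cross edge*, of mass $m_k$, $1-m_k$, $1-m_s$ and $1-m_s$ respectively. Let $n$ be the number of vertices. The resulting hypergraph has three properties.

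- **(H1)** Two distinct edges share at most one vertex.
- **(H2)** All masses are positive, and the masses at each vertex sum to one.
- **(H3)** The incidence vectors $\mathbf 1_e$ are linearly independent.

The first two follow directly from the construction. For the third, take a linear relation, and let $a$ be the coefficient of the output edge in one copy. The equations at $X_k$ and $Y_k$ show by downward induction that the edge of gate $k$ has coefficient $\nu_ka$, and its frame has coefficient $-\nu_ka$. The equation at $Y_0$ gives $\nu_0a=0$. Only the cross edges remain, and they are disjoint.

### 6.2 Proof of Theorem 3(b)

Use the vertices as an orthonormal basis of $V=\mathbb C^n$. A product of three vertices denotes their wedge product, viewed as a tensor with six entries $\pm1$. Each edge thus gives a monomial, with the order of factors in the table and any fixed order for cross edges.

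Let $T_0(u)$ be the sum of all edge monomials, where the output edge $e_0$ of the first copy has coefficient $u$. Obtain $T(z)$ by replacing the gate and output monomials of the first copy as follows:
$$\begin{array}{ll}
\text{sum:}&X_kY_iY_j-Y_k(X_iY_j+Y_iX_j),\\
\text{product:}&X_kY_iY_j-Y_kX_iX_j,\\
\text{copy:}&(X_kY_i-Y_kX_i)O_k,\\
\text{input }a:&(X_k-aY_k)Y_0O_k,\\
\text{output:}&X_sOO'.
\end{array}$$

**Step 1: $T(z)\approx T_0(f(z))$.** In the first copy substitute $X_k\mapsto X_k+u_kY_k$ for all $k$. This map has determinant one and fixes the frame and cross monomials.

In the expression for gate $k$, the term free of $X$'s cancels, because $u_k$ is the value of the gate. What remains is the gate monomial, plus multiples of monomials obtained from it by replacing $X_k$ with $Y_k$ and replacing the $Y$ of at least one operand with its $X$. The output becomes $f(z)Y_sOO'+X_sOO'$.

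Now assign integer weights $\lambda$ in the first copy.

- Give $Y_0$, $O'$ and all $O_k$ weight zero.
- For $k=1,\dots,s$, choose $\lambda(X_k)$ so that the edge of gate $k$ has total weight zero. Then put $\lambda(Y_k)=\lambda(X_k)-(s+1-k)$.
- Choose $\lambda(S_k)$ and $\lambda(O)$ so that the frames and the output edge have weight zero.

Use the weights $-\lambda$ in the second copy and $0$ in the third. Every edge has weight zero, and the sum of all weights is zero.

Each extra monomial of gate $k$ has weight at least $k-i>0$ for some operand $i$. The monomial $X_sOO'$ has weight one. So the one-parameter subgroup $t^\lambda$ of $\mathrm{SL}_n$ carries the substituted tensor to $T_0(f(z))$ as $t\to0$.

**Step 2: the capacity of $T_0(u)$.** An invertible diagonal matrix $g$, acting on all three factors, multiplies the monomial of $e$ by $g_e=\prod_{v\in e}g_v$. It multiplies capacities by $|\det g|^{3/n}$. By (H3), the numbers $g_e\in\mathbb C^\times$ can be prescribed freely. By (H2),
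$$|\det g|=\prod_e|g_e|^{\mu_e}.$$
Put $\theta=3/(n\nu_0)$. Taking $g_{e_0}=u\ne0$ and all other $g_e=1$ gives
$$\operatorname{cap}T_0(uu')=|u|^\theta\operatorname{cap}T_0(u').$$
The cases $u'=1$ and $u'=0$ show that $\operatorname{cap}T_0(u)=|u|^\theta\operatorname{cap}T_0(1)$ for all $u$, including $u=0$.

Another diagonal matrix takes $T_0(1)$ to $R=\sum_e\sqrt{\mu_e}\,e$. In each of the three directions, the slices of $R$ have disjoint supports by (H1) and equal norms by (H2). So its three marginals are multiples of the identity, and $\operatorname{cap}R=\|R\|>0$ by (F1). Hence $c'=\operatorname{cap}T_0(1)$ is positive. Step 1 and (F1) complete the proof. ∎

### 6.3 Proof of Theorem 3(c)

Add one more edge, of mass zero, joining the three copies of $Y_0$. Call this edge, the frames, and the cross edges of $O_k,O,O'$ *heavy*. The heavy edges partition the vertices. Call the other edges *light*. By (H2) and (H3), the only linear relation among all the edges is, up to scale,
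$$\sum_{e\text{ light}}\mu_e\mathbf 1_e=\sum_{e\text{ heavy}}(1-\mu_e)\mathbf 1_e . \tag{7}$$
All its coefficients are positive.

Obtain $T^+(z)$ and $T_0^+(u)$ from $T(z)$ and $T_0(u)$ by deleting the heavy monomials. Let $T^-\in(V^*)^{\otimes3}$ be the sum of the dual monomials $e^*$ of the heavy edges. The required point is $(T^+(z),T^-)$. Both transformations in Step 1 fix $T^-$, so this point is closure equivalent to $x_0(f(z))$, where $x_0(u)=(T^+_0(u),T^-)$.

If $u=0$, the edges occurring in $x_0(u)$ are linearly independent, since (7) involves $e_0$. So a diagonal matrix multiplies $x_0(0)$ by $1/2$, and $x_0(0)$ is in the null cone.

If $u\ne0$, the torus weights of $x_0(u)$ are $\mathbf 1_e$ for light edges and $-\mathbf 1_e$ for heavy edges. They are affinely independent, since their only linear relation has positive coefficients. So a diagonal matrix takes $x_0(u)$ to a nonzero multiple of
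$$y=\Big(\sum_{\text{light}}\sqrt{\mu_e}\,e,\ \sum_{\text{heavy}}\sqrt{1-\mu_e}\,e^*\Big).$$
For a matrix unit $E_{ab}$ we have $\langle y,E_{ab}y\rangle=0$. This follows from (H1) if $a\ne b$, and from (7) if $a=b$. By (F1), $y$ is not in the null cone. ∎

### 6.4 Proof of Corollary 4(a) and (b)

Part (a) follows from Theorem 3(b), Theorem 3(c) and (F6). The null cone problem in Theorem 3(c) is a special case of an OCI problem defining TOCI.

For (b), let a circuit compute an integer $N\ne0$. Apply Theorem 3(a) or 3(b) to $f(z)=zN+(1-z)$, and query the approximation oracle at $z=1$ and at $z=0$. Both values are finite. Their difference is $-\varepsilon\log|N|$ or $\theta\log|N|$ respectively. So polynomially many bits of precision determine $\log_2|N|$ within $0.1$.

To decide whether a given integer $N_0$ is positive, put $N=2N_0-1$. Use the estimate above to find $k\ge1$ such that $M=2^k$ satisfies $1/2\le M/|N|\le2$. Since $k$ has polynomially many bits, $M$ has a polynomial-size circuit.

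The integers $N+M$ and $N-M$ are odd, hence nonzero. Their absolute values differ by a factor of at least three, and $|N+M|$ is the larger exactly when $N_0>0$. Estimating both decides the sign. ∎
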